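\documentclass[11pt,letterpaper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\X}{\mathbb X}
\newcommand{\e}{\varepsilon}
\newcommand{\dd}{\mathrm d}
\newcommand{\cI}{\mathcal I}
\newcommand{\cG}{\mathcal G}
\newcommand{\cE}{\mathcal E}
\newcommand{\nn}{\mathsf n}
\newcommand{\SL}{\mathrm{SL}(2,\R)}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\mes}{mes}
\DeclareMathOperator{\dist}{dist}
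\DeclareMathOperator{\im}{Im}

\title[Two-scale amplifiers and the Schr\"odinger conjecture]{Two-scale amplifiers and the Schr\"odinger conjecture for decaying and limit-periodic potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 34L40; Secondary 47B36, 42C05, 81Q10}
\keywords{Schr\"odinger conjecture, generalized eigenfunctions, decaying potentials, limit-periodic operators, Floquet theory}

\begin{document}
\begin{abstract}
We disprove the Schr\"odinger conjecture for decaying potentials, under every
monotone decay bound that is not square integrable. If $\rho$ is nonincreasing
and $\int\rho^2=\infty$, there is a half-line potential with $|V|\le\rho$,
in the continuum or on the lattice, whose spectrum is purely absolutely
continuous inside the free spectrum, while at almost every energy there every
nonzero solution is unbounded. Earlier counterexamples had unbounded or
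recurrent potentials. We also make the solutions exceed any prescribed
subpolynomial rate, both for potentials of size $x^{-1/2+o(1)}$ and for a dense
set of limit-periodic potentials with purely absolutely continuous spectrum.
No power rate is possible. The construction inserts resonant blocks into an
enlarged cell of a periodic background. All blocks of one length can open gaps
only in a common neighborhood of the large-cell symmetry momenta, whose measure
is controlled at the smaller period. Elsewhere they amplify solutions and then
restore their size.
\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}
In one dimension, energies at which all solutions of the eigenvalue equation
are bounded carry absolutely continuous spectrum \cite{Si}. The
\emph{Schr\"odinger conjecture} is the converse: all solutions should be
bounded at almost every energy of the absolutely continuous spectrum.
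Maslov, Molchanov, and Gordon \cite{MMG} disproved it for an unbounded
potential, and Avila \cite{Av} for bounded ergodic potentials. For decaying
potentials it holds when $V(x)=O(x^{-1/2-\delta})$, by theorems of
Christ--Kiselev \cite{CK98} and Remling \cite{Rem}. To our knowledge, it was
not known whether it can fail for a potential that tends to zero. We show that
it fails under every monotone decay bound outside $L^2$, and we determine how
fast the solutions can grow.

The mechanism comes from the two-scale band geometry of Han and Gomez Solis
\cite{HGS} and Gomez Solis \cite{GS}, developed there for ballistic transport.
When a periodic operator is read in a much longer cell and then perturbed, its
bands can nearly collide only close to the symmetry momenta of the long cell.
One neighborhood serves all bands, and its size is governed by slopes in the
short cell. We use one such neighborhood for a whole family of perturbations,
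each tuned to a different energy. The family amplifies solutions at almost all
energies, but removes no more spectrum than a single member may.

\subsection{The setting and main results}
Let $\X$ be $\R$ or $\Z$, and set, respectively,
\[
 H_Vu=-u''+Vu,\qquad (H_Vu)(x)=u(x+1)+u(x-1)+V(x)u(x).
\]
Potentials are real and bounded, and continuous when $\X=\R$. A
\emph{solution at energy $E$} is a solution of $H_Vu=Eu$, with no condition at
infinity or at the origin. We write $H_V^+$ for the restriction to $x\ge0$
with a self-adjoint boundary condition. The interior of the free spectrum is
\[
 O=(0,\infty)\quad(\X=\R),\qquad O=(-2,2)\quad(\X=\Z).
\]
All results hold for both choices of $\X$, and ``almost every'' refers to
Lebesgue measure.

\begin{definition}
A half-line potential has \emph{Lebesgue spectrum on $O$} if, for every
boundary condition, the spectral measure of $H_V^+$ restricted to $O$ is
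equivalent to Lebesgue measure. A \emph{subpolynomial gauge} is a
nondecreasing function $g:[0,\infty)\to[1,\infty)$ with
$\log g(x)=o(\log x)$ as $x\to\infty$.
\end{definition}

\begin{theorem}[Decaying potentials]\label{thm:decay}
\leavevmode
\begin{enumerate}[label=\textup{(\alph*)}]
\item Let $\rho:[0,\infty)\to(0,\infty)$ be nonincreasing, with
$\int_0^\infty\rho^2=\infty$. There is a potential $V$, tending to zero, with
$|V|\le\rho$ and Lebesgue spectrum on $O$, such that for almost every $E\in O$
every nonzero solution is unbounded.
\item Let $g$ be a subpolynomial gauge. There is a potential $V$ with Lebesgue
spectrum on $O$ and $V(x)=O(x^{-1/2+\delta})$ for every $\delta>0$, such that
for almost every $E\in O$ every nonzero solution satisfies
\[
 \limsup_{x\to\infty}\frac{|u(x)|}{g(x)}=\infty.
\]
\end{enumerate}
\end{theorem}
For example, part (a) allows $|V(x)|\le(x\log x)^{-1/2}$ for large $x$.

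A potential is \emph{limit-periodic} if it is a uniform limit of periodic
potentials. Its \emph{hull} is the uniform closure of its translates.

\begin{theorem}[Limit-periodic potentials]\label{thm:lp}
Let $g$ be a subpolynomial gauge. There is a uniformly dense set of
limit-periodic potentials $V$ such that every $V^\sharp$ in the hull of $V$
has the following properties. The operator $H_{V^\sharp}$ has purely
absolutely continuous spectrum, and for almost every
$E\in\sigma(H_{V^\sharp})$ every nonzero solution satisfies
\[
 \limsup_{x\to+\infty}\frac{|u(x)|}{g(|x|)}
 =\limsup_{x\to-\infty}\frac{|u(x)|}{g(|x|)}=\infty.
\]
Each such $V$ has $p_n$-periodic approximants $V_n$, with
$p_{n+1}/p_n\in\N\setminus\{1\}$, for which
\begin{equation}\label{eq:class}
 p_{n+1}^{\alpha}e^{\eta p_n}\|V-V_n\|_\infty\longrightarrow0
 \qquad\text{for all }\alpha<\tfrac12,\ \eta>0.
\end{equation}
\end{theorem}
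Condition \eqref{eq:class} says that these operators lie in the two-scale
classes $\mathrm{EC}(\eta,\alpha)$ of \cite{GS} for $\alpha<1/2$.

On the lattice, the Dirichlet solution is the sequence of orthonormal
polynomials of the spectral measure. Theorem~\ref{thm:decay}(b) therefore has
the following consequence.

\begin{corollary}\label{cor:op}
For every subpolynomial gauge $g$ there is a compactly supported probability
measure, equivalent to Lebesgue measure on $(-2,2)$ and with only isolated
mass points outside $[-2,2]$, whose orthonormal polynomials $\varphi_n$
satisfy $\limsup_n|\varphi_n(E)|/g(n)=\infty$ for almost every $E\in(-2,2)$.
\end{corollary}

\subsection{Comparison with earlier results}
Avila's continuum counterexample \cite[Theorem 3]{Av} has purely absolutely
continuous spectrum for almost every phase, and he notes that it is weakly
mixing. His lattice counterexample \cite[Theorem 1]{Av} is almost periodic, and
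gives unbounded solutions on a positive-measure part of the absolutely
continuous spectrum. Neither theorem asserts a growth rate.
Theorem~\ref{thm:lp} gives almost periodic examples in both settings. It covers
almost all of the spectrum and every phase, and the rate is prescribed. For
analytic one-frequency potentials, in contrast, the conjecture is true
\cite{AFK}.

For decaying potentials, solutions are bounded at almost every positive energy
when $V\in L^q(0,\infty)$ with $1\le q<2$ \cite{CK01}. Square integrability
preserves the absolutely continuous spectrum \cite{DK}. The conjecture in that
class is a form of the nonlinear Carleson problem; see \cite{MTT},
\cite[Section 1.1]{Av}, and \cite{Den26} for the failure of a strong version.
We prove nothing about $L^2$ potentials. Theorem~\ref{thm:decay}(a) shows that
a positive result for them cannot extend to any larger class defined by a
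monotone bound. Random and sparse potentials outside $L^2$ also have unbounded
solutions \cite{KLS}, but they lose their absolutely continuous spectrum and so
do not test the conjecture.

In the Steklov problem, orthonormal polynomials can grow almost like $n^{1/2}$
at exceptional points \cite{ADT}. Corollary~\ref{cor:op} concerns almost every
point, and its weight is not required to be bounded below. The classical
almost-everywhere bound is $O(x^{1/2+\delta})$; see \cite{LS}. The following
fact shows that our gauges cannot be replaced by any power.

\begin{proposition}\label{prop:upper}
Let $V$ be bounded. For almost every $E$ in an essential support of the
absolutely continuous spectrum of $H_V^+$, every solution is $O(x^\delta)$ as
$x\to+\infty$, for every $\delta>0$.
\end{proposition}
We include this proposition only to certify optimality, and claim no priority
for it. It is not used in the constructions. The short proof in
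Appendix~\ref{app:upper} adapts ideas from \cite{BP,PR}.

\subsection{The geometric estimate and the proof}
Let the background have period $p$ and Floquet angle $\theta(E)$. In a suitable
frame, its transfer matrix over $2b$ cells is the rotation $R_{2b\theta}$.
Number these cells by $-b\le j<b$, and add in cell $j$ a bump of height
\begin{equation}\label{eq:block}
 w_j=\begin{cases}2s\cos(jt)/j,&a\le|j|<b,\\0,&\text{otherwise.}\end{cases}
\end{equation}
When $t$ is within $1/b$ of resonance with $2\theta$, the left half of this
\emph{block} amplifies solutions by a factor $(b/a)^{cs}$. The right half
undoes the amplification. In fact, for every $t$, resonant or not, the full
transfer matrix satisfies
\begin{equation}\label{eq:introblock}
 \|M(s)-R_{2b\theta}\|\le C|s|,
\end{equation}
with $C$ independent of $a$ and $b$. This estimate takes the place of the
min--max comparison in \cite{GS}, which is too weak here: the height $s/a$ of
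the perturbation far exceeds the width $1/b$ of a folded band.

By \eqref{eq:introblock}, all blocks of length $2b$ and small amplitude are
elliptic outside the single set $\{|\sin2b\theta|<\gamma\}$, which has measure
$O(\gamma)$. It is essential that this set is common to all of them. Each
energy feels about $b/a$ of the tuning frequencies that we use, and $b/a$ must
be much larger than $1/\gamma$. Separate exceptional sets could therefore cover
the whole spectrum.

Outside the common set, we raise and lower the amplitude slowly through a row
of blocks. The row is almost reflectionless. We then concatenate rows whose
frequencies sweep the spectrum. Random shifts make their residual reflections
add in square, and this gives the exact condition $\int\rho^2=\infty$.

Several ingredients have classical sources. The odd profile $1/j$ is Fej\'er's
building block for divergent Fourier series, and related recurrence
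coefficients occur in the Steklov problem \cite{DR}. Sweeping the point of
growth through the spectrum is in the spirit of Kolmogorov's example
\cite{Kol}. Slow deformation of elliptic matrices is the basic tool of
\cite{Av}, following \cite{FK}. Averaging over the positions of bumps goes back
to Pearson \cite{Pe}.

\subsection{Organization}
Section~\ref{sec:prelim} collects the spectral formulas and two elementary
lemmas. Section~\ref{sec:fold} treats period enlargement and proves
\eqref{eq:introblock}. Section~\ref{sec:amp} builds amplifiers from blocks, and
Section~\ref{sec:cascade} assembles them. Theorems~\ref{thm:decay} and
\ref{thm:lp} are proved in Sections~\ref{sec:decay} and~\ref{sec:lp}.
Section~\ref{sec:remarks} contains open questions, and the appendix proves
Proposition~\ref{prop:upper}.

\section{Preliminaries on transfer matrices}\label{sec:prelim}
Matrix norms are Euclidean operator norms, and $\mes$ is Lebesgue measure. Put
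\[
 J=\begin{pmatrix}0&-1\\1&0\end{pmatrix},\qquad R_\phi=e^{\phi J},\qquad
 \nn(A)=\tfrac12\tr(A^{\mathsf T}A).
\]
For $A\in\SL$ one has $\|A^{-1}\|=\|A\|$ and
\begin{equation}\label{eq:n}
 \nn(A)=1+\tfrac12\bigl(\|A\|-\|A\|^{-1}\bigr)^2.
\end{equation}
By polar decomposition, $A$ lies within $\|A\|-1$ of a rotation. A real
symmetric traceless matrix $Z$ anticommutes with $J$, so
\begin{equation}\label{eq:anti}
 R_{-\phi}ZR_\phi=ZR_{2\phi}.
\end{equation}

A matrix $A\in\SL$ is \emph{elliptic} if $|\tr A|<2$. It then has a unique
representation
\[
 A=U(A)R_{\phi(A)}U(A)^{-1},
\]
with $U(A)\in\SL$ symmetric and positive, and
$\phi(A)\in(0,\pi)\cup(\pi,2\pi)$. Indeed, $2\cos\phi=\tr A$ and
$U^2=-(A-\cos\phi)J/\sin\phi$, and positivity fixes the sign of $\sin\phi$.
Thus $U$ and $\phi$ are real-analytic, and $U=I$ at elliptic rotations.

Write $\vec u(x)=(u(x),u'(x))^{\mathsf T}$ on $\R$ and
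$\vec u(x)=(u(x),u(x-1))^{\mathsf T}$ on $\Z$. The transfer matrix
$T_V(E;y,x)\in\SL$ maps $\vec u(x)$ to $\vec u(y)$. The equation gives
\begin{equation}\label{eq:local}
 |\vec u(y)|\le C(E,\|V\|_\infty)\max_{|y'-y|\le1}|u(y')|.
\end{equation}
Real and imaginary parts of solutions are solutions. It therefore suffices to
prove growth of $|\vec u|$ for real $u$.

Let $\mu_V$ be the trace of the $2\times2$ spectral matrix of $H_V$ at the
origin. On $\Z$, this is the sum of the spectral measures of $\delta_0$ and
$\delta_{-1}$. It is locally finite and has the same null sets as the spectral
resolution of $H_V$. Let $\mu_V^+$ be the spectral measure of $H_V^+$,
normalized by the solution whose initial vector $v_0\in\R^2\setminus\{0\}$
specifies the boundary condition.

\begin{proposition}[Floquet and Weyl theory]\label{prop:floquet}
\leavevmode
\begin{enumerate}[label=\textup{(F\arabic*)}]
\item\label{F1} Let $V$ be $p$-periodic, with $p$ not necessarily minimal. The
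set $\cE_V$ of energies at which $T_V(E;p,0)$ is elliptic is a locally finite
union of disjoint open intervals, with closure $\sigma(H_V)$. On $\cE_V$ put
\[
 B(E)=U(T_V(E;p,0)),\qquad\theta(E)=\phi(T_V(E;p,0)).
\]
These functions are real-analytic, and $\theta'\ne0$.
\item\label{F2} For such $V$ and $x\in\X$, the measure $\mu_{V(\cdot+x)}$ is
absolutely continuous. Its density vanishes off $\cE_V$, and on $\cE_V$ equals
\[
 f_V(E,x)=\pi^{-1}\nn\bigl(T_V(E;x,0)B(E)\bigr).
\]
\item\label{F3} Let $B_0$ be the matrix $B$ for $V=0$ and $p=1$; it extends
continuously to $O$. If $V$ vanishes on $[x_0,\infty)$, then $\mu_V^+$ is
absolutely continuous on $O$, with density
$\pi^{-1}|B_0(E)^{-1}T_V(E;x_0,0)v_0|^{-2}$.
\item\label{F4} If $V_n\to V$ uniformly, then $\mu_{V_n}\to\mu_V$ and
$\mu_{V_n}^+\to\mu_V^+$ vaguely.
\end{enumerate}
\end{proposition}
These facts are standard; see \cite[Chapters 2 and 7]{Te1},
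\cite[Chapter 9]{Te2}, and \cite[Section XIII.16]{RS}. The two densities are
obtained by inserting Floquet or Jost solutions into the Weyl functions. In
\ref{F2}, one may replace $B$ by any matrix in $\SL$ that conjugates
$T_V(E;p,0)$ to a rotation, since two such matrices differ by a rotation on
the right.

The first lemma is a form of the Harris--Lutz transformation \cite{HL}.

\begin{lemma}[Oscillatory products]\label{lem:product}
Let $\Gamma_j=I+Q_{j+1}-Q_j+\Xi_j$, $j_0\le j<j_1$, be complex $2\times2$
matrices, and suppose that
\[
 \beta=\max_j\|Q_j\|+\sum_j\bigl(\|Q_{j+1}-Q_j\|\,\|Q_j\|+\|\Xi_j\|\bigr)
 \le\tfrac14.
\]
Then $\|\Gamma_{j-1}\cdots\Gamma_{j_0}-I\|\le C\beta$ for $j_0\le j\le j_1$,
with an absolute constant $C$.
\end{lemma}
\begin{proof}
Direct multiplication gives
\[
 (I+Q_{j+1})^{-1}\Gamma_j(I+Q_j)
 =I+(I+Q_{j+1})^{-1}\bigl[(Q_{j+1}-Q_j)Q_j+\Xi_j(I+Q_j)\bigr].
\]
The distances of these matrices from $I$ sum to at most $2\beta$. Their
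products are therefore within $e^{2\beta}-1$ of $I$. The conjugating factors
telescope, and the two that remain are $I+O(\beta)$.
\end{proof}

\begin{lemma}[Absolutely continuous limits]\label{lem:ac}
Let $\mu_n=f_n\,\dd E$ converge vaguely to a locally finite measure $\mu$ on an
open set $\mathcal O\subset\R$. Let $\cG_n\subset\mathcal O$ be Borel sets such
that $f_m\ge f_n/2$ on $\cG_n$ for all $m\ge n$, and
$\mu_n(S\setminus\cG_n)\to0$ for every compact $S\subset\mathcal O$. Then $\mu$
is absolutely continuous on $\mathcal O$, with density at least $f_n/2$ almost
everywhere on $\cG_n$.
\end{lemma}
\begin{proof}
Letting $m\to\infty$ gives $\mu\ge\frac12f_n\mathbf1_{\cG_n}\dd E$. The right
side is absolutely continuous, so $\mu_{\rm ac}$ obeys the same bound. For an
open set $S$ with compact closure in $\mathcal O$, it follows that
\[
 \mu(S)\le\liminf_n\mu_n(S)=\liminf_n\mu_n(S\cap\cG_n)\le2\mu_{\rm ac}(S).
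\]
Outer regularity gives $\mu\le2\mu_{\rm ac}$ on $\mathcal O$.
\end{proof}

\section{The geometry of period enlargement}\label{sec:fold}
In Sections~\ref{sec:fold}--\ref{sec:cascade}, a $p$-periodic background $V$ is
fixed. Its \emph{cells} are the intervals $[jp,(j+1)p)$. We also fix an
\emph{admissible set} $K\subset\cE_V$, meaning a nonempty finite union of
nondegenerate compact intervals on which $\sin2\theta\ne0$. By \ref{F1}, such
sets exhaust any bounded part of the spectrum up to arbitrarily small measure.
Constants $C,c>0$ depend only on $V$, $p$, and $K$; a subscript marks any
further dependence. Transfer matrices $T$ across whole cells are written in
the Floquet frame, that is, as $B^{-1}TB$. An unperturbed cell thus acts as
$R_\theta$.

\subsection{A common near-collision set}
For $E\in K$, define the resonant frequency $t_*=t_*(E)\in(0,\pi)$ by
$\cos t_*=\cos2\theta$. Let $\cI\subset(0,\pi)$ be the smallest interval
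containing $t_*(K)$. Since $|t_*'|=2|\theta'|\ge c$ on each component of $K$,
\begin{equation}\label{eq:pullback}
 \mes\{E\in K:t_*(E)\in S\}\le C\mes S
\end{equation}
for every Borel set $S$.

Read in a cell of length $2bp$, the background has monodromy $R_{2b\theta}$.
Its folded bands touch at the symmetry momenta, where $\sin2b\theta=0$. For
$b\in\N$ and $0<\gamma<1$, put
\[
 \mathcal B_{b,\gamma}=\{E\in K:|\sin2b\theta(E)|<\gamma\}.
\]
The next lemma is the form in which we use the near-collision geometry of
\cite[Section 4]{GS} and \cite[Section 3]{HGS}.

\begin{lemma}\label{lem:collision}
For every interval $\cI'$,
\begin{equation}\label{eq:collision}
 \mes\{E\in\mathcal B_{b,\gamma}:t_*(E)\in\cI'\}
 \le C\gamma\,(\mes\cI'+b^{-1}).
\end{equation}
If $E\in K\setminus\mathcal B_{b,\gamma}$, every $A\in\SL$ with
$\|A-R_{2b\theta}\|\le\gamma^2/4$ lies in a compact set of elliptic matrices
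that depends only on $\gamma$.
\end{lemma}
\begin{proof}
We have $|\sin2b\theta|=|\sin bt_*|$. The set
$\{t\in\cI':|\sin bt|<\gamma\}$ consists of at most $2+b\mes(\cI')/\pi$
intervals, each of length at most $\pi\gamma/b$. Now apply
\eqref{eq:pullback}. For the second assertion, $\|A\|\le2$ and
$|\tr A|\le2\sqrt{1-\gamma^2}+\gamma^2/2\le2-\gamma^2/2$.
\end{proof}

\subsection{Perturbing one small cell}
\begin{lemma}\label{lem:cell}
There is a function $0\le\chi\le1$, supported in $[0,p)$, with the following
property. For $E\in K$, write
\[
 B^{-1}T_{V+w\chi}(E;p,0)B=R_\theta\Gamma(w).
\]
Then $\Gamma$ is entire, and for complex $|w|\le1$,
\[
 \Gamma(w)=I+w(\nu J+Z)+O(|w|^2).
\]
Here $\nu=\nu(E)$ is real, $Z=Z(E)$ is real, symmetric, and traceless,
$|\nu|\le C$, and $c\le\|Z\|\le C$. If $\X=\R$, one may take
$\chi\in C_c^\infty(0,p)$.
\end{lemma}
\begin{proof}
Let $N_0=\left(\begin{smallmatrix}0&0\\1&0\end{smallmatrix}\right)$. The
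matrix $B^{-1}N_0B$ is nonzero and nilpotent, so it is not a multiple of $J$.
By compactness, the norm of its symmetric part is bounded below on $K$. On
$\Z$, take $\chi=\delta_0$; then $\Gamma(w)=I+wB^{-1}N_0B$. On $\R$, variation
of parameters gives analyticity, the remainder estimate, and
\[
 \Gamma'(0)=\int_0^p\chi(x)B^{-1}T_V(E;x,0)^{-1}N_0T_V(E;x,0)B\,\dd x.
\]
This matrix is real and traceless. As the support of $\chi\ne0$ shrinks to the
origin, $\Gamma'(0)/\int\chi$ tends to $B^{-1}N_0B$ uniformly on $K$. Fix
$\chi$ with support sufficiently close to the origin.
\end{proof}

\subsection{A resonant block in the large cell}
Let $a,b$ be integers with $2\le a<b\le a^2$, and let $t\in\cI$. A \emph{block}
of amplitude $s$ occupies $2b$ consecutive cells, numbered $-b\le j<b$. In cell
$j$ we add the corresponding translate of $w_j\chi$, with $w_j$ as in
\eqref{eq:block}. Put
\[
 \Gamma_j=R_{-j\theta}\Gamma(w_j)R_{j\theta},\qquad
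 S_j=\Gamma_{j-1}\cdots\Gamma_{-b}.
\]
By induction, the transfer matrix from the start of the block to the start of
cell $j$ is $R_{j\theta}S_jR_{b\theta}$. Across the whole block it is
\[
 M(s)=R_{b\theta}S_bR_{b\theta}.
\]
The distance from resonance enters through
\begin{equation}\label{eq:lambda}
 \lambda=\min\bigl\{1,(a|t-t_*|)^{-1}\bigr\}.
\end{equation}

\begin{proposition}[Block estimate]\label{prop:block}
There is $s_0\in(0,1/2]$, depending only on $V$, $p$, and $K$, such that the
following hold for $E\in K$ and complex $|s|\le s_0$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item $\|M(s)-R_{2b\theta}\|\le C|s|\lambda$.
\item If $|t-t_*|\ge1/a$, then $\|S_j-I\|\le C|s|$ for all $-b\le j\le b$.
\item If $|t-t_*|\le1/b$, then $S_0=e^{-shZ}(I+O(|s|))$, where
$h=\sum_{j=a}^{b-1}j^{-1}\ge\log(b/a)$.
\end{enumerate}
\end{proposition}
\begin{proof}
Choose $\iota=\pm1$ with $2\theta\equiv\iota t_*\pmod{2\pi}$, and put
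$\kappa=\iota(t_*-t)\in(-\pi,\pi)$. By Lemma~\ref{lem:cell}, \eqref{eq:anti},
and the identity $2\cos(jt)I=R_{jt}+R_{-jt}$,
\begin{equation}\label{eq:Gj}
 \Gamma_j=I+\frac sj\bigl(ZR_{j\kappa}+F_j\bigr)+O(|s|^2j^{-2}),
 \qquad a\le|j|<b,
\end{equation}
where
\[
 F_j=ZR_{\iota j(t_*+t)}+2\nu\cos(jt)J.
\]
For the remaining indices, $\Gamma_j=I$. The frequencies $t$ and $t_*+t$ stay
in a compact subset of $(0,2\pi)$. Hence the sum of $F_j$ over any integer
interval is $O(1)$. The corresponding sums of $R_{j\kappa}$ are
$O(|\kappa|^{-1})$. We split the block at
\[
 r=\min\bigl\{b,\max\{a,\lceil|\kappa|^{-1}\rceil\}\bigr\},
\]
with $r=b$ if $\kappa=0$.

\emph{Step 1: the outer parts.}
These are present only if $r<b$, and then $(r|\kappa|)^{-1}\le\lambda$. For
$r\le j\le b$, set
\[
 Q_j=-\sum_{i=j}^{b-1}\frac si(ZR_{i\kappa}+F_i).
\]
Summation by parts gives $\|Q_j\|\le C|s|/(j|\kappa|)$, and
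$\|Q_{j+1}-Q_j\|\le C|s|/j$. Thus \eqref{eq:Gj} has the form required in
Lemma~\ref{lem:product}, with $\beta\le C|s|/(r|\kappa|)$. On $-b<j\le-r$, use
instead the sum from $-b+1$ to $j-1$, with a plus sign; the bounds are the
same. If $s_0$ is small, all partial products along either outer part are
$I+O(|s|\lambda)$.

\emph{Step 2: the inner part.}
If $r=a$, all factors with $|j|<r$ equal $I$. Suppose that $r>a$. Then
$(r-1)|\kappa|<1$, so $r|\kappa|\le2$ and $\lambda=1$. For $-r<j\le r$, put
\[
 h_j=\sum_{\substack{-r<i<j\\|i|\ge a}}\frac1i,\qquad
 Y_j=e^{sh_jZ},\qquad \mathcal C_j(X)=Y_j^{-1}XY_j.
\]
Since $1/i$ is odd,
\begin{equation}\label{eq:return}
 Y_{-r+1}=Y_r=I.
\end{equation}
For $a\le|j|<r$ we have $|h_j|\le1+\log(r/|j|)$ and $Y_{j+1}=e^{sZ/j}Y_j$.
Require $s_0\|Z\|\le1/8$ on $K$. Then, for these $j$,
\begin{equation}\label{eq:conj}
 \|\mathcal C_j\|\le2(r/|j|)^{1/4},\qquad
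 \|\mathcal C_{j+1}-\mathcal C_j\|\le C|j|^{-1}(r/|j|)^{1/4}.
\end{equation}
Using \eqref{eq:Gj} and $\|R_{j\kappa}-I\|\le|j\kappa|$, we obtain
\[
 Y_{j+1}^{-1}\Gamma_jY_j=\mathcal C_j\bigl(e^{-sZ/j}\Gamma_j\bigr)
 =I+\frac sj\,\mathcal C_j(F_j)+\Xi_j,
\]
where
\[
 \|\Xi_j\|\le C|s|\bigl(|\kappa|+j^{-2}\bigr)(r/|j|)^{1/4}.
\]
For $|j|<a$ the conjugated factor is $I$. Since $r/a\le a$,
\[
 \sum_j\|\Xi_j\|\le C|s|\bigl(r|\kappa|+a^{-1}(r/a)^{1/4}\bigr)\le C|s|.
\]
Let $Q_j$ now be the partial sums of the terms $(s/j)\mathcal C_j(F_j)$,
$a\le|j|<r$, starting from the left. Summation by parts on each of the two
half-ranges, together with \eqref{eq:conj}, gives
\[
 \max_j\|Q_j\|\le C|s|a^{-1}(r/a)^{1/4},\qquad
 \sum_j\|Q_{j+1}-Q_j\|\le C|s|(r/a)^{1/4}.
\]
Using $r/a\le a$ again, Lemma~\ref{lem:product} applies with
$\beta\le C|s|$. Therefore
\begin{equation}\label{eq:inner}
 \Gamma_{j-1}\cdots\Gamma_{-r+1}=Y_j\bigl(I+O(|s|)\bigr),\qquad-r<j\le r.
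\end{equation}

\emph{Step 3: conclusion.}
By \eqref{eq:return} and \eqref{eq:inner}, the full inner product is
$I+O(|s|\lambda)$. Multiplying by the outer products proves (a). In case (b),
$r=a$, so only Step 1 is needed. In case (c), $r=b$ and $h_0=-h$, so the
assertion is \eqref{eq:inner} at $j=0$.
\end{proof}

\section{Amplifiers}\label{sec:amp}
A single block has reflection of order $s$. We suppress it by changing the
amplitude slowly, which is possible outside the near-collision set.

\begin{definition}
Let $D\ge4$ be an integer and $0<\e\le s_0/2$. An \emph{amplifier} with
parameters $(a,b,t,D,\e)$ consists of $D$ adjacent blocks with the same
$a,b,t$ and with amplitudes
\[
 s^{(m)}=\e\sin(\pi m/D),\qquad0\le m<D.
\]
Its transfer matrix is $A(E)=M(s^{(D-1)})\cdots M(s^{(0)})$. An \emph{initial
product} is the transfer matrix across its first $j$ cells, $0\le j\le2bD$.
\end{definition}
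The added potential has supremum norm at most $2\e/a\le1/a$.

\begin{proposition}\label{prop:amp}
For each $\gamma\in(0,1)$ there is $\e_\gamma>0$ such that the following hold
for $0<\e\le\e_\gamma$, uniformly in $a,b,t,D$. For every $E\in K$,
\begin{equation}\label{eq:trivial}
 \|A(E)\|\le e^{CD\lambda}.
\end{equation}
For $E\in K\setminus\mathcal B_{b,\gamma}$:
\begin{enumerate}[label=\textup{(\alph*)}]
\item $\|A(E)\|\le1+C_\gamma\lambda/D$.
\item If $|t-t_*|\ge1/a$, every initial product has norm at most
$1+C_\gamma\e$.
\item If $|t-t_*|\le1/b$, every $v\in\R^2$ is mapped by some initial product
to a vector of length at least $\frac\gamma8(b/a)^{c\e}|v|$.
\end{enumerate}
\end{proposition}
\begin{proof}
Estimate \eqref{eq:trivial} follows from Proposition~\ref{prop:block}(a). Now
let $E\notin\mathcal B_{b,\gamma}$. In Step 1, implied constants may depend on
$\gamma$.

\emph{Step 1: slow deformation.}
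Put $\mathcal M(y)=M(\e\sin\pi y)$ for $0\le y\le1$. Cauchy's estimate and
Proposition~\ref{prop:block}(a) give
$\|\mathcal M-R_{2b\theta}\|_{C^2}\le C\e\lambda$. For small $\e_\gamma$,
Lemma~\ref{lem:collision} places this path in a fixed compact set of elliptic
matrices. Hence $U(y)=U(\mathcal M(y))$ and $\phi(y)=\phi(\mathcal M(y))$
satisfy
\[
 \|U-I\|_{C^2}+\|\phi-\phi(0)\|_{C^2}=O(\e\lambda),\qquad U(0)=U(1)=I,
\]
and $|\sin\phi(0)|\ge\gamma$. Write $-U^{-1}U'=\psi J+X$, with $\psi$ real and
$X$ symmetric and traceless. Both are $O(\e\lambda)$ in $C^1$. A subscript $m$
will denote evaluation at $y=m/D$. Taylor's formula gives
\[
 U_{m+1}^{-1}U_m=\bigl(I+D^{-1}X_m+O(\e\lambda D^{-2})\bigr)R_{\psi_m/D}.
\]
Put $\omega_m=\phi_m+\psi_m/D$ and $\Phi_m=\sum_{i<m}\omega_i$. By
\eqref{eq:anti},
\begin{equation}\label{eq:adiabatic}
 R_{-\Phi_{m+1}}U_{m+1}^{-1}\mathcal M_mU_mR_{\Phi_m}
 =I+D^{-1}X_mR_{2\Phi_{m+1}}+O(\e\lambda D^{-2}).
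\end{equation}
For small $\e_\gamma$ we have $|\sin\omega_m|\ge\gamma/2$, and we may write
\[
 D^{-1}X_mR_{2\Phi_{m+1}}
 =D^{-1}X_m(I-R_{-2\omega_m})^{-1}\bigl(R_{2\Phi_{m+1}}-R_{2\Phi_m}\bigr).
\]
The coefficient of the last difference is $O(\e\lambda/D)$, and its increments
in $m$ are $O(\e\lambda/D^2)$. By summation by parts, the partial sums of these
terms are $O(\e\lambda/D)$. Their norms sum to $O(\e\lambda)$. Applying
Lemma~\ref{lem:product} to \eqref{eq:adiabatic} yields
\begin{equation}\label{eq:row}
 \mathcal M_{m-1}\cdots\mathcal M_0
 =U_mR_{\Phi_m}\bigl(I+O(\e\lambda/D)\bigr),\qquad0\le m\le D.
\end{equation}
At $m=D$ this proves (a). Together with Proposition~\ref{prop:block}(b), it
also proves (b).

\emph{Step 2: amplification of every direction.}
Let $m=\lfloor D/2\rfloor$. Blocks $m$ and $m+1$ both have amplitude at least
$\e/2$. Let $v_m,v_{m+1}$ be the images of $v$ at their starting points. For
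small $\e_\gamma$, \eqref{eq:row} and Proposition~\ref{prop:block}(a) give
\[
 |v_m|\ge\tfrac12|v|,\qquad v_{m+1}=R_{2b\theta}v_m+O(\e|v_m|).
\]
Choose a unit vector $\mathbf e$ with $Z\mathbf e=-\|Z\|\mathbf e$. By
Proposition~\ref{prop:block}(c), the vector at the center of block
$i\in\{m,m+1\}$ has $\mathbf e$-component
\[
 e^{s^{(i)}h\|Z\|}\bigl(\langle\mathbf e,R_{b\theta}v_i\rangle+O(\e|v_m|)\bigr).
\]
The inequality $|\sin(y-y')|\le|\cos y|+|\cos y'|$ shows that
\[
 |\langle\mathbf e,R_{b\theta}v_m\rangle|
 +|\langle\mathbf e,R_{2b\theta}R_{b\theta}v_m\rangle|\ge\gamma|v_m|.
\]
If $\e_\gamma$ is small, one of the two components therefore has modulus at
least $\frac\gamma4e^{\e h\|Z\|/2}|v_m|$. This proves (c).
\end{proof}

\section{Cascades of amplifiers}\label{sec:cascade}
\subsection{Square summation of reflections}
A \emph{slot} for an amplifier is an interval of $(2D+1)b$ cells. The amplifier
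may be placed in it with any shift $r\in\{0,\dots,b-1\}$. Consider finitely
many amplifiers, with parameters $(a_i,b_i,t_i,D,\e)$, in disjoint slots
numbered from left to right. All other cells are unperturbed. Let $A_i$ be
their transfer matrices, and $\lambda_i$ their weights \eqref{eq:lambda}. Let
$\Pi_i$ be the transfer matrix from the start of the first slot to the end of
the $i$th, with $\Pi_0=I$.

\begin{lemma}\label{lem:shift}
Suppose that $\sum_ib_i^{-1}\le5$, that $0<\eta\le1$, and that
\[
 \sum_i(\|A_i(E)\|-1)^2\le\eta^2
\]
on a Borel set $K'\subset K$. Then the shifts can be chosen so that
$\max_i\|\Pi_i(E)\|\le1+2\eta^{1/4}$ on a Borel set $G\subset K'$ with
$\mes(K'\setminus G)\le C\eta^{1/2}$.
\end{lemma}
\begin{proof}
Choose the shifts $r_i$ independently and uniformly. Fix $E\in K'$ and put
$\delta_i=\|A_i\|-1\le\eta$. Up to a rotation on the left, $\Pi_i$ equals
$A_iR_{r_i\theta}\Pi$, where $\Pi$ is $\Pi_{i-1}$ multiplied on the left by a
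fixed rotation. Write
\[
 A_i^{\mathsf T}A_i=\nn(A_i)I+X,\qquad\Pi\Pi^{\mathsf T}=\nn(\Pi_{i-1})I+X',
\]
with $X,X'$ symmetric and traceless. Then $\nn(A_i)\le1+2\delta_i^2$,
$\|X\|\le3\delta_i$, and $\|X'\|\le\nn(\Pi_{i-1})$. By \eqref{eq:anti},
\[
 \nn(\Pi_i)=\nn(A_i)\nn(\Pi_{i-1})+\tfrac12\tr(XR_{2r_i\theta}X').
\]
The mean of $R_{2r_i\theta}$ has norm at most $(b_i|\sin\theta|)^{-1}$. Thus
\[
 \mathbb E[\nn(\Pi_i)\mid r_1,\dots,r_{i-1}]\le(1+\beta_i)\nn(\Pi_{i-1}),
 \qquad\beta_i=2\delta_i^2+C\delta_i/b_i,
\]
and $\sum_i\beta_i\le C\eta$. Consequently
$\nn(\Pi_i)\prod_{j>i}(1+\beta_j)-1$ is a nonnegative supermartingale with
initial value at most $C\eta$. The maximal inequality gives
\[
 \mathbb P\bigl\{\max_i\nn(\Pi_i)>1+\eta^{1/2}\bigr\}\le C\eta^{1/2}.
\]
Integrate over $K'$, select the shifts by Fubini's theorem, and use
\eqref{eq:n}.
\end{proof}

Suppose that a group of amplifiers shares the parameters $a,b$, and that its
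frequencies are spaced by $1/b$. Then $\sum\lambda_i^2\le Cb/a$. The
exceptional set in Proposition~\ref{prop:amp} is the same for the entire group,
so
\begin{equation}\label{eq:group}
 \sum_i(\|A_i(E)\|-1)^2\le\frac{C_\gamma b}{aD^2},
 \qquad E\in K\setminus\mathcal B_{b,\gamma}.
\end{equation}

\subsection{A cascade under a prescribed decay bound}
\begin{proposition}\label{prop:envelope}
Take $V=0$ and $p=1$. Let $\rho$ be positive and nonincreasing, with
$\rho\to0$ and $\int_0^\infty\rho^2=\infty$. Let $0<\tau\le1/4$, $L\ge1$, and
let $x_0\ge0$ be an integer. There are an integer $x_1>x_0$, a potential $W$
supported in $[x_0,x_1)$ with $|W|\le\rho$, and a Borel set $G\subset K$ with
$\mes(K\setminus G)\le\tau$, such that for $E\in G$ and $v\in\R^2$,
\[
 \|B^{-1}T_W(E;x_1,x_0)B\|\le1+\tau,\qquad
 \max_{x_0\le y\le x_1}|B^{-1}T_W(E;y,x_0)Bv|\ge L|v|.
\]
\end{proposition}
\begin{proof}
First choose $\gamma$ to be a sufficiently small multiple of $\tau$, and put
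$\e=\e_\gamma$. Next choose a power of two $q\ge2$ with
$\frac\gamma{16}q^{c\e}\ge L$. Choose $\eta$ so that $2\eta^{1/4}\le\tau$ and
the measure loss in Lemma~\ref{lem:shift} is at most $\tau/3$. Then choose
$D\ge4$ with $C_\gamma q/D^2\le\eta^2/2$, where $C_\gamma$ is the constant in
\eqref{eq:group}. The last parameter, $b_0\ge q^2$, will be taken large. Below,
$b$ runs through the powers of two with $b\ge b_0$, and $a=b/q$.

\emph{Step 1: slots.}
The sets
\[
 \mathcal X_b=\{x\in\Z:x\ge x_0,\ q/b\le\rho(x+1)<2q/b\}
\]
are finite integer intervals, possibly empty. They are ordered from left to
right by $b$, and they cover all large integers. Hence
$\sum_bb^{-2}\#\mathcal X_b=\infty$. The cells indexed by $\mathcal X_b$
contain
\[
 n_b=\left\lfloor\frac{\#\mathcal X_b}{(2D+1)b}\right\rfloor
\]
disjoint slots with parameter $b$. An amplifier in such a slot has height at
most $1/a=q/b$, so it lies below $\rho$. Since $\sum_bb^{-1}<\infty$,
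\begin{equation}\label{eq:diverge}
 \sum_b\frac{n_b}b=\infty.
\end{equation}

\emph{Step 2: frequencies.}
Number all these slots from left to right, with parameters $b_i$. Set
$t_1=\min\cI$ and $t_{i+1}=t_i+1/b_i$, and keep the slots for which
$t_i\in\cI$. By \eqref{eq:diverge}, finitely many are kept, and their intervals
$[t_i,t_{i+1})$ cover $\cI$. Also $\sum_ib_i^{-1}\le\pi+1<5$. For each value
$b$ that occurs, let $\cI_b$ be the interval
$\bigcup_{b_i=b}[t_i,t_{i+1})$. Place in slot $i$ the amplifier with parameters
$(b_i/q,b_i,t_i,D,\e)$.

\emph{Step 3: excluded energies.}
Remove from $K$ every $E$ for which, for some $b$, either
\begin{itemize}
\item $t_*(E)\in\cI_b$ and $E\in\mathcal B_{b,\gamma}$, or
\item $t_*(E)\notin\cI_b$ and $\dist(t_*(E),\cI_b)<b^{-1/2}$.
\end{itemize}
Call the remaining set $K'$. By \eqref{eq:collision} and \eqref{eq:pullback},
\[
 \mes(K\setminus K')\le C\gamma\sum_b(\mes\cI_b+b^{-1})+C\sum_bb^{-1/2}
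 \le C\gamma+Cb_0^{-1/2}.
\]
This is at most $2\tau/3$ by the choice of $\gamma$, once $b_0$ is large.

\emph{Step 4: reflections.}
Let $E\in K'$. By \eqref{eq:group}, the group with $t_*\in\cI_b$ contributes at
most $\eta^2/2$ to $\sum_i(\|A_i\|-1)^2$. In any other group,
$|t_i-t_*|\ge b^{-1/2}$, and so
\[
 \lambda_i\le\frac q{b|t_i-t_*|}\le qb^{-1/2},\qquad
 \sum_{b_i=b}\lambda_i^2\le Cq^2b^{-1/2}.
\]
For large $b_0$, \eqref{eq:trivial} gives $\|A_i\|-1\le CD\lambda_i$ in these
groups. Their total contribution is at most $CD^2q^2b_0^{-1/2}$, which is below
$\eta^2/2$ if $b_0$ is large.

Lemma~\ref{lem:shift} now supplies the shifts and a set $G$ with
$\mes(K\setminus G)\le\tau$, on which $\max_i\|\Pi_i\|\le1+\tau$. Let $x_1$ be
the end of the last slot; this proves the first inequality. For $E\in G$,
choose $i$ with $t_*\in[t_i,t_{i+1})$. The vector entering amplifier $i$ has
length at least $|v|/2$. Proposition~\ref{prop:amp}(c) raises its length to at
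least $\frac\gamma{16}q^{c\e}|v|\ge L|v|$.
\end{proof}

\subsection{A cascade with power amplification}
We return to a general periodic background. For a perturbation $W$, write
\[
 \Pi(j)=B^{-1}T_{V+W}(E;jp,0)B.
\]

\begin{proposition}\label{prop:power}
For $0<\tau\le1/4$ there are $\zeta>0$ and an unbounded set of positive
integers $N$ with the following property. For each such $N$ there are a
potential $W$ supported in $[0,Np)$ and a Borel set $G\subset K$ with
$\mes(K\setminus G)\le\tau$, such that:
\begin{enumerate}[label=\textup{(\alph*)}]
\item As $N\to\infty$, $\|W\|_\infty=o(N^{-1/2+\tau})$ and
$\sup_G\|\Pi(N)\|\to1$.
\item For each $0\le j\le N$, $\|\Pi(j)\|\le1+\tau$ on $G$, apart from a set of
measure at most $\tau$ that may depend on $j$.
\item $\max_{0\le j\le N}|\Pi(j)v|\ge N^\zeta|v|$ for all $E\in G$ and
$v\in\R^2$.
\end{enumerate}
\end{proposition}
\begin{proof}
By \eqref{eq:collision}, choose $\gamma$ with
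$\mes\mathcal B_{b,\gamma}\le\tau/2$ for all $b$. Choose $\e\le\e_\gamma$ with
$C_\gamma\e\le\tau/2$ in Proposition~\ref{prop:amp}(b). For large $b$, put
\[
 a=\lceil b^{1-\tau}\rceil,\qquad D=\lceil b^\tau\rceil.
\]
Use one amplifier for each frequency $t_i=\min\cI+(i-1)/b$ in $\cI$, in
adjacent slots starting at the origin. The total number $N$ of cells satisfies
$cb^{2+\tau}\le N\le Cb^{2+\tau}$. We have $\|W\|_\infty\le b^{-1+\tau}$, and
$(2+\tau)(\frac12-\tau)<1-\tau$. This proves the first assertion of (a).

By \eqref{eq:group}, Lemma~\ref{lem:shift} applies on
$K\setminus\mathcal B_{b,\gamma}$ with $\eta^2=C_\gamma b^{-\tau}\to0$. It gives
the shifts and the set $G$, with $\max_i\|\Pi_i\|\to1$ uniformly on $G$. This
completes (a).

If $jp$ lies in slot $i$, exclude the energies with $|t_*-t_i|<1/a$. They have
measure at most $C/a$, and Proposition~\ref{prop:amp}(b) proves (b) at the
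other energies. Finally, each $E\in G$ has $|t_*-t_i|\le1/b$ for some $i$.
Proposition~\ref{prop:amp}(c) gives the factor $\frac\gamma{16}(b/a)^{c\e}$,
which exceeds $N^\zeta$ for $\zeta=c\e\tau/4$ and large $b$.
\end{proof}

\section{Proof of Theorem~\ref{thm:decay}}\label{sec:decay}
We use the free background with $p=1$ and treat both parts together. In part
(a) we may assume that $\rho\to0$; otherwise replace $\rho$ by
$(\inf\rho)(1+x)^{-1/2}$.

\subsection{Choice of parameters}
Let $O_n$ be nondegenerate compact intervals increasing to $O$. Start with
$V_1=0$, $x_1=1$, and $\tau_0=1/4$. Suppose that $V_n$ is supported in
$[0,x_n)$, and put
\[
 L_n=\max_{E\in O_n}\|B_0(E)^{-1}T_{V_n}(E;x_n,0)\|.
\]
Choose $0<\tau_n\le\tau_{n-1}/2$ with $\tau_nL_n^2\le1/n$. Choose an admissible
$K_n\subset O_n$ with $\mes(O_n\setminus K_n)\le\tau_n$.

For part (a), apply Proposition~\ref{prop:envelope} with $K_n$, $\tau_n$,
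$L=nL_n$, and starting point $x_n$. For part (b), apply
Proposition~\ref{prop:power} with $K_n$ and $\tau_n$, and translate the
resulting potential by $x_n$. In this case take $N\ge x_n$ so large that
\[
 \sup_G\|\Pi(N)\|\le1+\tau_n,\qquad
 \|W\|_\infty\le(2N)^{-1/2+\tau_n},\qquad N^\zeta\ge nL_ng(2N+1),
\]
and put $x_{n+1}=x_n+N\le2N$. The last condition can be met because $g$ is
subpolynomial.

In either case we obtain $W_n$, supported in $[x_n,x_{n+1})$, and a set
$G_n\subset O_n$ with $\mes(O_n\setminus G_n)\le2\tau_n$. Put
$V_{n+1}=V_n+W_n$ and $V=\sum_nW_n$. In part (a), $|V|\le\rho$. In part (b),
$|V(x)|\le x^{-1/2+\tau_n}$ on $[x_n,x_{n+1})$, and $\tau_n\to0$. Thus $V$ has
the required decay, and $V_n\to V$ uniformly.

\subsection{Absolute continuity}
Let $\cG_n=\bigcap_{m\ge n}G_m$. Then $\mes(O_n\setminus\cG_n)\le4\tau_n$, so
$\bigcup_n\cG_n$ has full measure in $O$. Fix a boundary condition, and let
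$f_n>0$ be the density of $\mu_{V_n}^+$ on $O$. By \ref{F3},
$f_{m+1}\ge(1+\tau_m)^{-2}f_m$ on $G_m$. Since $\sum_{m\ge1}\tau_m\le1/4$,
\[
 f_m\ge e^{-1/2}f_n\ge\tfrac12f_n\quad\text{on }\cG_n,\qquad m\ge n.
\]
Also $f_n\le L_n^2/(\pi|v_0|^2)$ on $O_n$, which gives
$\mu_{V_n}^+(O_n\setminus\cG_n)\to0$. By \ref{F4} and Lemma~\ref{lem:ac},
$\mu_V^+$ is absolutely continuous on $O$, with almost everywhere positive
density.

\subsection{Growth}
Let $E\in\bigcup_n\cG_n$, and let $u$ be a nonzero real solution. For all large
$n$, we have $E\in G_n$ and
$|B_0^{-1}\vec u(x_n)|\ge|\vec u(0)|/L_n$. Taking $g=1$ in part (a), our
choices give in both cases
\[
 \max_{x_n\le y\le x_{n+1}}|B_0(E)^{-1}\vec u(y)|
 \ge n\,g(x_{n+1}+1)\,|\vec u(0)|.
\]
Together with \eqref{eq:local} and the monotonicity of $g$, this proves the
theorem.\qed

\section{Proof of Theorem~\ref{thm:lp}}\label{sec:lp}
\subsection{One periodic step}
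We now repeat a cascade periodically. This is a second period enlargement, and
its symmetry momenta must also be avoided.

\begin{proposition}\label{prop:step}
Let $V$ be $p$-periodic, $\Lambda>\inf\sigma(H_V)$, and $0<\tau\le1/4$. Put
$\Sigma=\sigma(H_V)\cap(-\infty,\Lambda]$. There are $\zeta>0$ and arbitrarily
large $P\in p\N$ for which some $P$-periodic potential $\widetilde V$, with
$\|\widetilde V-V\|_\infty\le P^{-1/2+\tau}$, has the following property. For
every $x\in\X$ there is a Borel set
$G(x)\subset\Sigma\cap\sigma(H_{\widetilde V})$ with
$\mes(\Sigma\setminus G(x))\le\tau$, on which
\begin{gather}
 f_{\widetilde V}(E,x)\ge(1-\tau)f_V(E,x),\label{eq:stepdensity}\\
 \max_{0\le\pm y\le2P}|T_{\widetilde V}(E;x+y,x)v|\ge P^\zeta|v|
 \label{eq:stepgrowth}
\end{gather}
for all $v\in\R^2$ and both signs.
\end{proposition}
\begin{proof}
Choose an integer $k\ge2$ with $\mes(\Sigma)/k\le\tau/4$. By \ref{F1}, there
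are an admissible $K\subset\Sigma$ and $\gamma'>0$ such that
$\mes(\Sigma\setminus K)\le\tau/4$ and
\begin{equation}\label{eq:nonres}
 |\sin r\theta|>2\gamma'\quad\text{on }K,\qquad1\le r\le k.
\end{equation}
Apply Proposition~\ref{prop:power} with a tolerance $\tau'\le\tau/4$, to be
fixed in terms of $V$, $K$, and $\tau$. Below, $o(1)$ refers to $N\to\infty$
and is uniform in $E$ and $x$.

Polar decomposition gives $\Pi(N)=R_{\Phi(E)}+o(1)$ on $G$, with $\Phi$
measurable. By \eqref{eq:nonres}, each $E\in G$ has at most one
$r\in\{0,\dots,k-1\}$ with $|\sin(\Phi+r\theta)|\le\gamma'$. For some $r$,
therefore, the set
\[
 G'=\{E\in G:|\sin(\Phi+r\theta)|>\gamma'\}
\]
satisfies $\mes(G\setminus G')\le\tau/4$. Put $P=(N+r)p$, and let
$\widetilde V$ be the $P$-periodic extension of $V+W$ from $[0,P)$. The
required norm bound holds for large $N$.

On $G'$, the matrix $R_{r\theta}\Pi(N)$ is elliptic for large $N$, and
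$\widetilde U=U(R_{r\theta}\Pi(N))=I+o(1)$. Thus
$G'\subset\sigma(H_{\widetilde V})$, and $\widetilde B=B\widetilde U$
conjugates $T_{\widetilde V}(E;P,0)$ to a rotation.

By periodicity, assume that $x=jp+x'\in[0,P)$ with $0\le x'<p$. Define $G(x)$
by removing from $G'$ the exceptional set of Proposition~\ref{prop:power}(b)
for the index $\min\{j,N\}$. The four losses of measure sum to at most $\tau$.
On $G(x)$, the matrix $\Pi(j)$ is within $\tau'$ of a rotation $R$. Since
$\|W\|_\infty\to0$,
\begin{equation}\label{eq:frames}
 \begin{aligned}
 T_{\widetilde V}(E;x,0)\widetilde B
 &=T_{\widetilde V}(E;x,jp)\,B\,\Pi(j)\,\widetilde U\\
 &=T_V(E;x',0)BR+O(\tau')+o(1),
 \end{aligned}
\end{equation}
where the constant in $O(\tau')$ depends only on $V$, $p$, and $K$. By
\ref{F2}, $f_{\widetilde V}(E,x)=f_V(E,x)+O(\tau')+o(1)$. Since
$f_V\ge1/\pi$ on $K$, \eqref{eq:stepdensity} follows for small $\tau'$ and
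large $N$.

Let $u$ solve the equation for $\widetilde V$, with $\vec u(x)=v$. The length
of $\widetilde B^{-1}\vec u(mP)$ is independent of $m\in\Z$, and by
\eqref{eq:frames} it is at least $c|v|$. Each of the intervals $[x,x+2P]$ and
$[x-2P,x]$ contains a full period $[mP,(m+1)P]$.
Proposition~\ref{prop:power}(c) gives a point in that period at which
$|\vec u|\ge cN^\zeta|v|$. Halving $\zeta$ proves \eqref{eq:stepgrowth} for
large $N$.
\end{proof}

\subsection{Choice of parameters}
Let $V_1$ be any periodic potential, with period $p_1$, and let $0<d_0\le1$. It
suffices to construct $V$ within $d_0$ of $V_1$. Put $\tau_0=1/4$ and
$\Lambda_n=\|V_1\|_\infty+n+1$. Given a $p_n$-periodic $V_n$, write
$\Sigma_n=\sigma(H_{V_n})\cap(-\infty,\Lambda_n]$, and make three choices in
order.

First, choose $0<\tau_n\le\tau_{n-1}/2$ so that
\begin{equation}\label{eq:ui}
 \int_Sf_{V_n}(E,x)\,\dd E\le\frac1n
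 \quad\text{for all }x\in\X\text{ and }S\subset\Sigma_n
 \text{ with }\mes S\le2\tau_n.
\end{equation}
This is possible because $f_{V_n}(E,x)\le C_nf_{V_n}(E,0)$ on $\Sigma_n$, and
the latter function is integrable there.

Second, choose $0<d_n\le\min\{d_{n-1}/2,p_n^{-1/2}\}$ so that every potential
$V'$ with $\|V'-V_n\|_\infty\le d_n$ satisfies
\begin{equation}\label{eq:specstable}
 \mes\bigl((\sigma(H_{V'})\cap(-\infty,\Lambda_n])\setminus\Sigma_n\bigr)
 \le\tau_n
\end{equation}
and, if $n\ge2$,
\begin{equation}\label{eq:Tstable}
 \|T_{V'}(E;y,x)-T_{V_n}(E;y,x)\|\le1,
 \qquad E\in\Sigma_{n-1},\ |x-y|\le2p_n.
\end{equation}
For \eqref{eq:specstable}, note that $\sigma(H_{V'})$ lies within $d_n$ of
$\sigma(H_{V_n})$, which has finitely many bands below $\Lambda_n+1$.
Condition \eqref{eq:Tstable} follows from continuous dependence on the
potential.

Third, apply Proposition~\ref{prop:step} to $V_n$, $\Lambda_n$, and $\tau_n$.
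Call the output $V_{n+1}$ and $G_n(x)$, and take $P=p_{n+1}\ge2p_n$ so large
that
\[
 P^{-1/2+\tau_n}\le d_n/2,\qquad P^\zeta\ge2n\,g(2P+1),\qquad P\ge e^{np_n}.
\]

The uniform limit $V=\lim V_n$ satisfies $\|V-V_n\|_\infty\le d_n$. Moreover,
\[
 \|V-V_n\|_\infty\le p_{n+1}^{-1/2+\tau_n}+d_{n+1}\le2p_{n+1}^{-1/2+\tau_n},
 \qquad e^{\eta p_n}\le p_{n+1}^{\eta/n}.
\]
This proves \eqref{eq:class}.

\subsection{Passage to every element of the hull}
Let $V^\sharp=\lim_kV(\cdot+y_k)$. After passing to a subsequence, $y_k$
converges modulo $p_n$ to a point $x_n$, for every $n$. Then
$x_{n+1}\equiv x_n\pmod{p_n}$ and
$\|V^\sharp-V_n(\cdot+x_n)\|_\infty\le d_n$. Put
\[
 f_n=f_{V_n}(\cdot,x_n)=f_{V_n}(\cdot,x_{n+1}),\qquad
 G_n=G_n(x_{n+1}),\qquad\cG_n=\bigcap_{m\ge n}G_m.
\]
Since $G_m\subset\Sigma_{m+1}$,
\[
 \Sigma_n\setminus\cG_n\subset\bigcup_{m\ge n}(\Sigma_m\setminus G_m),
 \qquad\mes(\Sigma_n\setminus\cG_n)\le2\tau_n.
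\]
By \eqref{eq:ui}, the integral of $f_n$ over
$(-\infty,\Lambda_n]\setminus\cG_n$ is at most $1/n$. By
\eqref{eq:stepdensity}, $f_m\ge f_n/2$ on $\cG_n$ for $m\ge n$. Now \ref{F4}
and Lemma~\ref{lem:ac} show that $H_{V^\sharp}$ has purely absolutely
continuous spectrum.

By \eqref{eq:specstable}, almost every $E\in\sigma(H_{V^\sharp})$ belongs to
some $\cG_n$. Fix such an $E$ and a nonzero real solution $u$. Apply
\eqref{eq:stepgrowth} at $x=x_{n+1}$, and \eqref{eq:Tstable} with index $n+1$
and $V'=V^\sharp(\cdot-x_{n+1})$. For all large $n$ and both signs, this gives
\[
 \max_{0\le\pm y\le2p_{n+1}}|\vec u(y)|\ge n\,g(2p_{n+1}+1)\,|\vec u(0)|.
\]
The maximizing points tend to $\pm\infty$, because $\vec u$ is locally
bounded. Estimate \eqref{eq:local} completes the proof.\qed

\section{Remarks and open questions}\label{sec:remarks}
\begin{remark}[Where the two thresholds come from]
For fixed $\e$, $D$, and $b/a$, an amplifier has squared $L^2$ norm of order
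$1/b$, and it serves an energy interval of length of order $1/b$. A full sweep
thus uses an amount of $L^2$ mass that does not depend on the scales involved.
This explains the condition on $\rho$. The growth exponent at one stage is
proportional to $\e$, and $\e$ must be small in terms of the measure that this
stage may lose. Summable losses force the exponents to tend to zero, but each
stage may be arbitrarily long. This explains the class of gauges.
\end{remark}

\begin{remark}[Open quantitative questions]
Theorem~\ref{thm:decay} gives the extreme decay and the extreme growth in
separate statements. We have not determined the largest growth compatible with
a given bound $\rho\notin L^2$. Our limit-periodic construction does not reach
$\alpha=1/2$ in \eqref{eq:class}. At that endpoint the perturbation has small
$L^2$ norm on each new period, whereas our cascades require a large norm.
\end{remark}

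\appendix
\section{Power growth is impossible}\label{app:upper}
\begin{proof}[Proof of Proposition~\ref{prop:upper}]
Put $u^{[1]}=u'$ on $\R$ and $u^{[1]}(x)=-u(x+1)$ on $\Z$. On $\Z$, the symbol
$\int_x^y$ means summation over $(x,y]$. Let $u_1,u_2$ be the solutions with
$(u,u^{[1]})(0)=(1,0)$ and $(0,1)$, respectively. For $\im z>0$, let
$u_+=u_1+m(z)u_2$ be the solution that is square integrable at $+\infty$. The
energies at which $m(E)=m(E+i0)$ exists, is finite, and has positive imaginary
part form an essential support of the absolutely continuous spectrum. Almost
every such energy is a point of approximate continuity of $m(\cdot+i0)$. Fix
one, $E_0$, and put
\[
 m_0=m(E_0),\qquad u_-=u_1+\overline{m_0}u_2,\qquad
 \omega(E)=\left|\frac{m(E)-m_0}{m(E)-\overline{m_0}}\right|\le1.
\]
Constants below may depend on $V$ and $E_0$, but not on $x$.

\emph{Step 1: a Herglotz function.}
Every solution at energy $z$ satisfies
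\[
 \im(\bar uu^{[1]})(y)=\im(\bar uu^{[1]})(x)-\im z\int_x^y|u|^2.
\]
Hence $\im(\bar u_-u_-^{[1]})(x)<0$ for $x\ge0$, and
$\im(\bar u_+u_+^{[1]})(x)=\im z\int_x^\infty|u_+|^2$. It follows that
\[
 F_x(z)=\frac{u_+^{[1]}(x,z)}{u_+(x,z)}-\frac{u_-^{[1]}(x,z)}{u_-(x,z)}
 =\frac{m(z)-\overline{m_0}}{u_+(x,z)u_-(x,z)}
\]
is a Herglotz function. Since $V$ is bounded, the equation gives
$|u_+(x)|^2\le C\int_x^{x+2}|u_+|^2$ at $z=E_0+i$. Thus
$|F_x(E_0+i)|\ge c$.

For real $E$ with $\im m(E)>0$, we have $F_x(E)=\xi-\overline{\xi_0}$, where
$\xi$ and $\xi_0$ are the images of $m(E)$ and $m_0$ under the same real
M\"obius map of determinant one. Invariance of the pseudohyperbolic distance
gives
\[
 |\cos\arg F_x(E)|\le\frac{|\xi-\xi_0|}{|\xi-\overline{\xi_0}|}=\omega(E).
\]
When $m(E)$ is real, $\omega(E)=1$. Consequently
$|\arg F_x(E)-\pi/2|\le\frac\pi2\omega(E)$ almost everywhere. The exponential
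representation of $F_x$ now yields, for $0<\eta<1$,
\begin{align*}
 \left|\log\left|\frac{F_x(E_0+i\eta)}{F_x(E_0+i)}\right|\right|
 &=\frac1\pi\left|\int_\R\Bigl(\frac y{y^2+\eta^2}-\frac y{y^2+1}\Bigr)
   \Bigl(\arg F_x(E_0+y)-\frac\pi2\Bigr)\dd y\right|\\
 &\le\int_\R\frac{\omega(E_0+y)}{(|y|+\eta)(1+y^2)}\,\dd y.
\end{align*}
The averages of $\omega$ over $[E_0-r,E_0+r]$ tend to zero with $r$. A dyadic
decomposition shows that the last integral is $o(\log(1/\eta))$. For every
$\delta\in(0,1)$, therefore,
\begin{equation}\label{eq:green}
 |u_+(x,E_0+i\eta)\,u_-(x,E_0+i\eta)|\le C_\delta\eta^{-\delta},
 \qquad x\ge0,\ 0<\eta<1.
\end{equation}

\emph{Step 2: passage to the real axis.}
Let $\psi=u_1+m_0u_2$ at energy $E_0$. It has no zeros, and $\psi,\bar\psi$
span the solutions. For a solution $u$ at $z=E_0+i\eta$, let $u^0$ be the
solution at $E_0$ with the same initial data. Variation of parameters gives
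\[
 |u(y)-u^0(y)|\le\frac{\eta|\psi(y)|}{\im m_0}\int_0^y|\psi u|.
\]
Here $u_-^0=\bar\psi$ and $|u_+^0-\psi|\le|m(z)-m_0||\psi|/\im m_0$. Take
\[
 \eta=\eta_0\Bigl(1+\int_0^x|\psi|^2\Bigr)^{-1},
\]
with $\eta_0$ small and independent of $x$. Dividing the integral inequality
by $|\psi(y)|$ and taking the supremum over $[0,x]$ gives first
$|u_\pm|\le2|\psi|$, and then $|u_\pm|\ge|\psi|/2$, on that interval. By
\eqref{eq:green}, $\Psi(x)=\sup_{[0,x]}|\psi|^2$ satisfies
\[
 \Psi(x)\le C_\delta\bigl(1+x\Psi(x)\bigr)^\delta.
\]
Hence $\Psi(x)=O(x^{\delta/(1-\delta)})$. Since $\delta$ is arbitrary, the
proposition follows.
\end{proof}

\end{document}
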